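\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\rat}{\mathrm{rat}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Bounded hyperbolic components of disjoint type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a hyperbolic component of disjoint type, in any degree and with any critical multiplicities, is bounded in moduli space if and only if none of its pinching deformations is obstructed. We also determine the multipliers at which it tends to infinity. The proof combines quadratic differentials with Berkovich dynamics.
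\end{abstract}
\maketitle

\section{Introduction}

Write $\rat_d$ for the space of M\"obius conjugacy classes of rational maps of degree $d\ge2$, and call a subset \emph{bounded} if its closure is compact. Milnor \cite{Milnor93} asked how to decide whether a given hyperbolic component is bounded. We answer this question for components of disjoint type.

A rational map is of \emph{disjoint type} if it has as many attracting cycles as distinct critical points. It is then hyperbolic, and each attracting cycle attracts exactly one critical point. Let $m_1,\dots,m_N$ be the multiplicities of the critical points. A \emph{hyperbolic component of disjoint type} is the connected component $\HH$ of such a map among the hyperbolic classes with these critical multiplicities. If all $m_j=1$, then $\HH$ is open in $\rat_d$. If $N=2$, it is a bicritical component of type D. In every case $\HH$ is swept out by a holomorphic family $f_s$, $s\in\DD^N$, whose $j$th attracting cycle has multiplier $\lambda_j=s_j^{m_j}$. The set
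\[
\partial^\infty\HH:=\{\sigma\in\overline{\DD}^N:\ [f_{s^k}]\to\infty\text{ for some sequence }s^k\to\sigma\}
\]
is closed, and it is empty exactly when $\HH$ is bounded.

Call $\sigma\in\overline{\DD}^N$ \emph{rational} if each coordinate of modulus one is a root of unity. Halve these coordinates, and let $f$ be the map with the resulting parameter. If $|\sigma_j|=1$, the $j$th multiplier of $f$ is a positive multiple of a root of unity, say of order $q$. At a point of this cycle, take $q$ straight rays in the Koenigs coordinate that are permuted by the return map and miss the grand orbit of the critical point. They lift to $q$ arcs, or \emph{legs}, joining the attracting point to repelling periodic points. We call their union, and each of its forward images, a \emph{star}. The stars form a finite graph $\Gamma_\sigma$ that $f$ maps homeomorphically onto itself. We say $\sigma$ is \emph{obstructed} if $\Gamma_\sigma$ contains a simple closed curve.

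Our main result is that these obstructions account for all divergence.

\begin{theorem}\label{main}
Let $\HH$ be a hyperbolic component of disjoint type. Then $\partial^\infty\HH$ is the closure of the set of obstructed rational points. In particular, $\HH$ is bounded if and only if no rational point is obstructed.
\end{theorem}

That obstructed points lie in $\partial^\infty\HH$ is due to Makienko \cite{Makienko} and Tan \cite{Tan}; our contribution is the converse. The closure is needed. For the component of $z^2$, the obstructed points are the pairs $(\omega,\bar\omega)$ with $\omega\ne1$ a root of unity, and $\partial^\infty\HH$ is a circle.

\begin{corollary}\label{jordan}
Suppose the periodic Fatou components of a map of disjoint type are Jordan domains, and any two of the same period have at most one common boundary point. Then its hyperbolic component is bounded.
\end{corollary}

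A topological argument also recovers the theorem of Epstein \cite{Epstein00} for $d=2$ and of Nie and Pilgrim \cite{NP} for general $d$.

\begin{corollary}\label{bicritical}
A bicritical component of type D whose two attracting cycles have periods at least two is bounded.
\end{corollary}

Here is an outline of the proof. Given a divergent sequence, we push its multipliers towards a region where a theorem of Cui and Tan \cite{CT} gives compactness. The speed at which this moves the Julia set is read off from a double pole of an almost invariant quadratic differential. If the speed stays bounded, the divergence survives and we find an obstruction. If it does not, a return map must be close to a rotation whose two poles lie in attracting cycles, with multipliers $\lambda$ and $\lambda'$. A count of critical points shows that the distance to the rotation is governed by $\lambda\lambda'-1$. We can then steer $\lambda$ and $\lambda'$ to roots of unity while the maps still diverge.

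We take from \cite{NP} the use of curve selection to pass to the Berkovich line, in the setting of Kiwi \cite{Kiwi}. The contraction of quadratic differentials with double poles is Epstein's \cite{Epstein99}, following Thurston. However, \cite{Epstein00,NP} classify the degenerate limits and then apply the Fatou--Shishikura inequality. We apply the contraction before passing to the limit, and so need no classification.

We end with related work and the cases left open. Nie and Pilgrim \cite{NPnewton} also treat quartic Newton maps. McMullen \cite{McMullen} conjectured that components with Sierpi\'nski carpet Julia sets are bounded. Luo \cite{Luo} excluded quasi postcritically finite degenerations in such components, and Dudko and Luo \cite{DL} proved the conjecture for disjoint type with simple critical points. This is the closest earlier result, and Corollary \ref{jordan} contains its boundedness statement. Their proof uses a priori bounds for Siegel disks, and gives information on the closure that we do not recover. For general disjoint type components with simple critical points, they conjecture that rational points are dense in $\partial^\infty\HH$ \cite[Conjecture 1.9]{DL}. They announce a proof in a sequel, which we have not seen. Theorem \ref{main} proves this density.

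We do not treat components in which one cycle attracts several critical points, such as the bicritical types B and C. Our argument needs the multipliers to be a full set of coordinates, and there they are not.

\section{Deformations of maps of disjoint type}

In this section we fix $\HH$, recall the results on pinching, and compute how fast the Julia set moves with the multipliers.

\subsection*{The parameter polydisk}
The family $f_s$ comes from the standard surgery that models the $j$th return map on the main hyperbolic component of $z^{m_j+1}+c$; see \cite[\S9]{Milnor12}. All Fatou components are simply connected, and the Julia set moves holomorphically. Varying a nonzero $s_j$ is the same as deforming quasiconformally in the $j$th basin. Nonzero multipliers are local coordinates for the conjugacy classes with the given critical multiplicities.

Let $n_j$ be the period of the $j$th cycle, $z_j$ a marked point of it, and $c_j$ the critical point it attracts. Let $\XX$ be the set of tuples $(f,z_1,\dots,z_N,s)$ with $s\in(\DD^*)^N$ and with the marked map $f$ conjugate to $f_s$. It is a connected component of a set defined by polynomial equations and inequalities, so it is semialgebraic. We use \emph{curve selection} in the following form \cite{BCR}: if a nonnegative semialgebraic function has infimum $0$, then it tends to $0$ along a semialgebraic arc $t\mapsto x(t)$ as $t\downarrow0$. Semialgebraic functions of small $t>0$ are convergent Puiseux series.

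\subsection*{Obstructed points}
An obstruction has only two possible shapes.

\begin{lemma}\label{shape}
A simple closed curve in $\Gamma_\sigma$ separates the Julia set. Either it consists of two legs of one star, whose Fatou component is then not a Jordan domain, or it consists of four legs of two stars, centered in different cycles of the same period.
\end{lemma}

\begin{proof}
Uniformize the Fatou component of a star, so that the return map becomes a Blaschke product. The legs end at distinct points of the unit circle. Otherwise two adjacent legs, hence all of them, would end at one point. The Blaschke product would then permute them cyclically while preserving their linear order at that point. This proves the assertions about separation and Jordan domains.

Let $\Gamma_0$ be a component of $\Gamma_\sigma$, of period $p$. The automorphism $f^p$ of this plane graph preserves the cyclic order at each vertex. It therefore extends to a homeomorphism of the sphere conjugate to a rotation of finite order. The center of a star with at least two legs is fixed by a nontrivial power of the rotation, so it is one of the two poles. Thus a simple closed curve in $\Gamma_0$ passes through at most two centers, and these have period $p$. They lie in different cycles, since an iterate carrying one to the other would preserve $\Gamma_0$.
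\end{proof}

\subsection*{Pinching}
Each basin of a hyperbolic map $f$ with nonzero multiplier has a quotient torus, punctured at the critical orbits. Let $\mathcal A$ be a finite union of disjoint annuli in these punctured tori whose core curves lift to arcs. It is \emph{separating} if the closures of finitely many of its lifts together separate the Julia set.

\begin{theorem}\label{pinching}
\begin{enumerate}
\item \cite{Makienko,Tan} If $\mathcal A$ is separating, the pinching path supported on $\mathcal A$ diverges in $\rat_d$.
\item \cite[Theorem 1.7]{CT} If $\mathcal A$ is not separating, the quasiconformal deformations of $f$ supported on the lifts of $\mathcal A$ form a bounded set.
\end{enumerate}
\end{theorem}

When $|\sigma_j|=1$ we write
\begin{equation}\label{tau}
s_j=\sigma_j\exp(2\pi i\tau_j/m_j),\qquad \im\tau_j>0.
\end{equation}

\begin{corollary}\label{horodisk}
Let $\sigma$ be rational. If it is obstructed, then $\sigma\in\partial^\infty\HH$. If not, then for some $R$ the class $[f_s]$ is bounded on the set $H_\sigma$ defined by $s_j=\sigma_j$ when $|\sigma_j|<1$ and $\im(-1/\tau_j)\ge R$ when $|\sigma_j|=1$.
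\end{corollary}

\begin{proof}
The legs project to one closed curve in each torus with $|\sigma_j|=1$. Thicken these curves to flat annuli, forming $\mathcal A$. Cut along its curve, the $j$th torus is a cylinder of modulus $\im(-1/\tau_j)/q^2$. Stretching and twisting the annulus realizes every $\tau_j$ with $\im(-1/\tau_j)$ large, and pinching makes $\tau_j\to0$. If $\sigma$ is obstructed, then $\mathcal A$ is separating by Lemma \ref{shape}. Otherwise $\Gamma_\sigma$ is a forest missing the critical orbits. Then every $f^{-n}(\Gamma_\sigma)$ is a forest, and $\mathcal A$ is not separating.
\end{proof}

\subsection*{Measuring divergence}
Let $B$ be a triple of repelling periodic points of $f_s$. Consider all cross-ratios $\chi$ of four distinct points of $B\cup f_s^{-1}(B)$. Let $u_B(s)$ be the largest hyperbolic distance in $\CC\setminus\{0,1\}$ from such a $\chi$ to $-1$. For large $P$, let $u_P$ be the minimum of $u_B$ over the triples with periods at most $P$.

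\begin{lemma}\label{size}
The function $u_P$ is Lipschitz for the hyperbolic metric of $\DD^N$, and tends to infinity when $[f_s]\to\infty$. Given a set on which $[f_s]$ is bounded, $u_P$ is bounded on it for all large $P$.
\end{lemma}

\begin{proof}
The first assertion is the Schwarz lemma. If $u_B$ is bounded, normalize $B=\{0,1,\infty\}$. The zeros, poles and preimages of $1$ then stay apart, so $f_s$ stays in a compact set. Finally, every rational map has three repelling periodic points that are not critical values, and for these $u_B$ is bounded nearby. The last assertion follows by compactness.
\end{proof}

\subsection*{Quadratic differentials}
Let $f=f_s$ with $s\in(\DD^*)^N$. Take four preperiodic points of the Julia set, normalized as $0,1,\infty,\chi$. Let $A$ be the union of their forward orbits, and put
\[
\phi=\frac{dz^2}{z(z-1)(z-\chi)}.
\]
Its $L^1$ norm $\|\phi\|_1$ is $O(1+|\log|\chi||+|\log|\chi-1||)$, and is bounded below when $|\chi|\le1$.

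Let $Q$ be the space of rational quadratic differentials with at most simple poles on $A$, at most double poles on the attracting cycles, and no other poles. We require the coefficient $b_j$ of $dz^2/z^2$ to be the same at all points of the $j$th cycle.

\begin{lemma}\label{differential}
There is a unique $\psi\in Q$ with $\psi-f_*\psi=\phi$. It has the following properties.
\begin{enumerate}
\item For $F=f^n$, both $\|\psi-F_*\psi\|_1$ and $\int(F_*|\psi|-|F_*\psi|)$ are at most $n\|\phi\|_1$.
\item If only $s_j$ varies, $\chi$ moves with hyperbolic speed $2\pi|b_j|\,|\dot\lambda_j/\lambda_j|/\|\phi\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the complement of a small forward invariant neighborhood of the attracting cycles, so that $F^{-1}\Sigma\subset\Sigma$. For every $\psi\in Q$,
\begin{equation}\label{loss}
\int_\Sigma\bigl(F_*|\psi|-|F_*\psi|\bigr)+\int_{\Sigma\setminus F^{-1}\Sigma}|\psi|
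=\int_\Sigma\bigl(|\psi|-|F_*\psi|\bigr)\le\|\psi-F_*\psi\|_1 .
\end{equation}
Both terms on the left are nonnegative, so $1-f_*$ is injective on $Q$. Its image has at most simple poles, located on $A$, on the set $C$ of attracting periodic points, and at the $N$ critical values. Such differentials form a space of dimension at most $|A|+|C|+N-3=\dim Q$. Hence $\psi$ exists and is unique. Since $\psi-F_*\psi=\sum_{k<n}f^k_*\phi$, assertion (1) follows from \eqref{loss}.

For (2), let $\kappa$ be the Koenigs coordinate of the $j$th basin. Let $\mu=\frac{\kappa}{\bar\kappa}\frac{d\bar\kappa}{d\kappa}$ on this basin and $\mu=0$ elsewhere. This invariant Beltrami differential gives $\dot\lambda_j/\lambda_j=2\log|\lambda_j|$ and fixes the other multipliers. It moves $\chi$ with speed $2|\int\mu\phi|/\|\phi\|_1$, since the Teichm\"uller metric for four marked points is hyperbolic. By invariance,
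\[
\int_\Sigma\mu\phi=\int_{\Sigma\setminus f^{-1}\Sigma}\mu\psi .
\]
As $\Sigma$ increases, the right side tends to the integral of $b_j|d\kappa/\kappa|^2$ over a fundamental annulus. This is $2\pi b_j\log(1/|\lambda_j|)$.
\end{proof}

\subsection*{Tame cycles}
Given constants $n_0\ge1$ and $C_0$, call the $j$th cycle \emph{tame} if
\[
|\lambda_j^{n_0}-1|^2\le C_0(1-|\lambda_j|).
\]
With suitable constants, this holds when $\lambda_j$ stays in a compact subset of $\DD$. It also holds when $\sigma_j$ is a root of unity and $\im(-1/\tau_j)\ge1$.

\begin{lemma}\label{tame}
If the $j$th cycle is tame, the hyperbolic distance from $c_j$ to $f^{n_0n_j}(c_j)$ in their Fatou component is bounded in terms of $n_0$, $C_0$ and $m_j$.
\end{lemma}

\begin{proof}
The return map is conjugate to a Blaschke product $g$ of degree $k=m_j+1$, fixing $0$ with multiplier $\lambda=\lambda_j$ and having one critical point $c\in\DD$. It equals $z^k$ up to composition with automorphisms of $\DD$. Writing $|c|=e^{-y}$, we get $|\lambda|=k\sinh y/\sinh ky$, so $1-|\lambda|=O((1-|c|)^2)$. The Schwarz--Pick lemma for $g^{n_0}(z)/z$ gives
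\[
|g^{n_0}(c)-c|\le|\lambda^{n_0}-1|+\frac{2n_0(1-|\lambda|)}{1-|c|}=O(1-|c|).
\]
Since $|g^{n_0}(c)|\le|c|$, the lemma follows.
\end{proof}

\section{Berkovich dynamics of maps of disjoint type}

In this section a \emph{family} is a semialgebraic arc in $\XX$. We show that a large coefficient $b_j$ forces a return map to be close to a rotation, and then measure how close.

\subsection*{Berkovich space}
See \cite{BR,Kiwi} for background. Let $\LL$ be the completion of the field of Puiseux series, with $\|t\|=e^{-1}$. For convergent series, $\|a\|<\|b\|$ means $a(t)=o(b(t))$. A family defines a map $f\in\LL(z)$ acting on the Berkovich line $\mathbf P^1$. The closed balls $\xi_{a,r}=\{\|z-a\|\le r\}$, $r>0$, form a tree in $\mathbf P^1$, and each defines a norm $\|\cdot\|_\xi$ on $\LL(z)$. Points of $\LL\cup\{\infty\}$ are called \emph{classical}.

A type II point $\xi$ has a coordinate $z=a+t^\rho u$. In it, a nonzero rational function is $h=t^\nu(\tilde h(u)+o(1))$, where $\|h\|_\xi=e^{-\nu}$ and $\tilde h\ne0$ is the \emph{reduction}. Directions at $\xi$ correspond to points of the $u$-sphere, and $\|h\|$ increases in the directions of the poles of $\tilde h$. In coordinates at $\xi$ and $f(\xi)$, the maps $f_t$ converge off a finite set to the \emph{tangent map}.

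At a boundary point of $\{\|h-1\|<1\}$, the reduction of $h$ is nonconstant. This gives the following principle.
\begin{itemize}
\item[$(*)$] If $\|h-1\|<1$ at one point of a subtree, and $h$ has constant reduction at all its type II points, then $\|h-1\|<1$ on the whole subtree.
\end{itemize}

\subsection*{Twin cycles}
Let $F=f^{n_j}$, and let $z'\ne z_j$ be an attracting fixed point of $F$. Use a coordinate with $z_j=0$ and $z'=\infty$, and define
\[
E(z)=\frac{F(z)}{\lambda_jz},\qquad
\eta_j=\max_{z\in\widehat\CC}\ \min\Bigl\{|E(z)-1|,\ \min_p|z/p-1|\Bigr\},
\]
where $p$ runs over the finite poles of $F$. Thus $F$ is within $\eta_j$ of a linear map outside disks of relative size $\eta_j$. The number $\eta_j$ is positive, and depends continuously and semialgebraically on the marked map.

Suppose $\lambda_j\to\omega_j$ along a family, with $|\omega_j|=1$. Put
\[
\delta_j=\begin{cases}|\lambda_j-\omega_j|&\text{if $\omega_j$ is a root of unity,}\\ 1&\text{otherwise.}\end{cases}
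\]
Then $\|\lambda_j^k-1\|\ge\|\delta_j\|$ for all $k\ne0$, with equality if $\omega_j^k=1$ or $\omega_j$ is not a root of unity. We say the $j$th cycle has a \emph{twin}, the cycle of $z'$, if $\eta_j=o(\delta_j)$. The \emph{tube} $T$ is the closure of
\[
\{\xi_{a,r}:\ a\ne0,\ r\ge\|\delta_ja\|\}.
\]
Its only classical points are $0$ and $\infty$. If $\delta_j=1$, it is the segment $[0,\infty]$.

\begin{lemma}\label{twins}
Suppose the $j$th cycle has a twin, with index $j^*$.
\begin{enumerate}
\item For all sufficiently divisible $n$, the tube is a component of the fixed locus of $f^n$.
\item We have $j^*\ne j$, $n_{j^*}=n_j$ and $\lambda_j\lambda_{j^*}=1+o(\delta_j)$.
\item Two pairs of twins are equal or disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\|E-1\|<\|\delta_j\|$ on $T$, the map $F$ acts on $T$, and on the directions at its points, as multiplication by $\lambda_j$. So $f^n$ fixes $T$ and moves every direction leaving $T$. This proves (1).

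The map $f$ sends components of the fixed locus into components, and is injective on classical periodic points. Hence an iterate fixing one end of $T$ fixes the other. Likewise, an iterate sending an end of $T$ to an end of another tube matches the other ends too. This gives the equality of periods and (3). Finally $E(\infty)=1/(\lambda_j\lambda_{j^*})$, and $j^*\ne j$ because $\|\lambda_j^2-1\|\ge\|\delta_j\|$.
\end{proof}

\subsection*{A large coefficient produces a twin}

\begin{proposition}\label{large}
Along a family, let $\phi$ and $\psi$ be as in Lemma \ref{differential}, depending semialgebraically on $t$. If $|\omega_j|=1$ and $|b_j|\delta_j^2\to\infty$, then the $j$th cycle has a twin.
\end{proposition}

\begin{proof}
Put $z_j=0$, and drop the index $j$ from $b_j,\lambda_j,\omega_j,\delta_j$. For a quadratic differential $\theta=\theta(z)\,dz^2$, define
\[
w_\theta(\xi_{a,r})=r^2\|\theta\|_{\xi_{a,r}}.
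\]
This is independent of the coordinate. At a type II point, $\theta_t=t^{-\log w_\theta}(\tilde\theta+o(1))$ for a nonzero rational quadratic differential $\tilde\theta$. The slope of $\log w_\theta$ in a direction is $-2$ minus the order of $\tilde\theta$ there, and these orders sum to $-4$. If $\|\theta_t\|_1=O(\log(1/t))$, then $w_\theta\le1$.

Write $w=w_\psi$ and $W=\{w>1\}$. The set $W$ has finitely many components, since $w$ decreases away from the convex hull of the zeros and poles of $\psi$. Let $W_0$ be the component containing the small balls about $0$, where $w=\|b\|>1$.

\smallskip\noindent\textbf{Step 1: no cancellation.}
Let $F$ be any iterate of $f$ fixing $0$. We claim that $F(W_0)\subset W_0$, and that at each type II point of $W_0$ the tangent map has degree one and
\begin{equation}\label{invariant}
\|F^*\psi/\psi-1\|<1,\qquad w_{F^*\psi-\psi}\le1 .
\end{equation}

Take a type II point $\xi$ and a small generic disk in its $u$-sphere. Each inverse branch of $F_t$ on this disk converges, in the coordinate of a preimage $\xi'$ of $\xi$, to an inverse branch of the tangent map. It pulls $\psi_t$ back to a differential of size $t^{-\log w(\xi')}$. Call the branch \emph{heavy} if $\xi'\in W$.

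By Lemma \ref{differential}(1), the sum of these pullbacks differs from $\psi_t$ by $O(\log(1/t))$ in $L^1$. By the same lemma and the triangle inequality, any two pullbacks $\theta_1,\theta_2$ satisfy
\[
\int\bigl(|\theta_1|+|\theta_2|-|\theta_1+\theta_2|\bigr)=O(\log(1/t)).
\]
If both branches are heavy, divide by the smaller of their sizes and let $t\to0$. The ratio of their leading terms is then positive almost everywhere, and so is a positive constant.

Thus heavy branches do not cancel. It follows that $\xi\in W$ if and only if $\xi$ has a preimage in $W$, and then $w(\xi)=\max w(\xi')$. Moreover, $F^*\psi/\psi$ has constant reduction at each $\xi'\in W$. It is within norm less than $1$ of $1$ only if the branch at $\xi'$ is the only one of maximal size.

The function $F^*\psi/\psi$ equals $1$ at $0$, so $(*)$ gives the first inequality in \eqref{invariant} on $W_0$. Hence at most one branch over any point lands in $W_0$, and the tangent maps there have degree one. Next, $F$ induces a surjection of the finite set of components of $W$. This is a bijection, and it fixes $W_0$. So a branch landing in $W_0$ is the only heavy one, which gives the second inequality.

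\smallskip
From now on $F=f^{n_j}$. We find $z'$ such that, with $z'=\infty$,
\begin{equation}\label{goal}
\|E-1\|<\|\delta\|\quad\text{on }T.
\end{equation}

\smallskip\noindent\textbf{Step 2: $\omega$ is not a root of unity.}
Suppose $F$ fixes a type II point of $W_0$, and fixes a direction there with multiplier $\omega^{\pm1}$. By Step 1, the tangent map is an irrational rotation preserving $\tilde\psi$. So $\tilde\psi$ is a multiple of $du^2/u^2$. Along an initial segment in the other fixed direction, $w$ is constant and the points are fixed, with the same tangent map.

Starting from $0$ and continuing in this way, we obtain a segment in the convex hull of the poles of $\psi$. It ends at a double pole $z'$ fixed by $F$. With $z'=\infty$, all tangent maps on $[0,\infty]$ are $u\mapsto\omega u$. This is \eqref{goal}.

\smallskip\noindent\textbf{Step 3: $\omega$ has order $q$.}
Put $\Phi=F^q$, $V=\Phi(z)-z$ and $\Theta=\psi(z)V^2$. Then $\beta:=\Theta(0)=b(\lambda^q-1)^2$ satisfies $\|\beta\|>1$. Let $\varepsilon(\xi_{a,r})=\|V\|_{\xi_{a,r}}/r$, so that $\|\Theta\|=w\varepsilon^2$. At a type II point, $\varepsilon<1$ means that $\Phi$ fixes the point with the identity as tangent map.

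Let $Y$ be the component of
\[
\{\varepsilon<1,\ \|\Theta-\beta\|<\|\beta\|\}
\]
containing the small balls about $0$. On $Y$ and its boundary we have $w\varepsilon^2=\|\beta\|$, so these points lie in $W_0$. The boundary points are of type II.

Suppose $\varepsilon<1$ at a boundary point, of radius $r$. By Taylor's formula, $\Phi^*\psi-\psi$ equals $(\Theta'/V)\,dz^2$ up to a differential $\theta$ with $w_\theta\le w\varepsilon^2$. So \eqref{invariant} gives $r\|\Theta'\|\le\varepsilon\|\beta\|<\|\beta\|$. Then $\Theta$ has constant reduction and the point lies in $Y$, a contradiction.

Hence $\varepsilon=1$ and $w=\|\beta\|$ at each boundary point. The tangent map of $\Phi$ there is a M\"obius map other than the identity, and fixes the direction of $Y$ with multiplier $1$. It is therefore a translation, and $\tilde\psi$ is a multiple of $du^2$.

Inside $Y$, the reduction of $\Theta$ is constant, so all orders of $\tilde\psi$ are even. None is positive. Indeed, if we follow a direction of positive order, then at every later point some forward direction has positive order. The function $w$ decreases, and we reach the boundary of $Y$ with backward order less than $-4$. This is impossible for $du^2$.

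So the nonzero orders at a point of $Y$ are $(-2,-2)$ or $(-4)$. The points of the first kind form a segment from $0$ to a double pole $z'$, on which $w=\|b\|$. Away from it, $\log w$ decreases with slope $-2$. With $z'=\infty$, the closure of $Y$ is therefore the tube $T$. By $(*)$, we have $\|z^2\psi(z)/b-1\|<1$ on $T$.

The tube is a component of the fixed locus of $\Phi$, so $F$ preserves it and fixes $\infty$. By \eqref{invariant}, $\|(zF'/F)^2-1\|<1$ on $T$. Then $(*)$ gives $\|zF'/F-1\|<1$, that is, $\|zE'/E\|<1$ on $T$.

Suppose \eqref{goal} fails. Since $E(0)=1$, there is a point of $T$ where $\|E-1\|=\|\delta\|$ and $E-1$ has nonconstant reduction. Follow the poles of the reductions. The norm increases, and we leave $T$ at a point $\xi_{a,r}$ with $r=\|\delta a\|$. There
\[
\|\delta\|\le\|E-1\|=r\|E'\|=\|\delta\|\,\|zE'\|<\|\delta\|\max(1,\|E-1\|),
\]
which is impossible.

\smallskip\noindent\textbf{Step 4: conclusion.}
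Let $x\ne0,\infty$ be classical. The open ball $\|z/x-1\|<\|\delta\|$ has its boundary point on $T$. Either it contains a pole of $F$, or $\|E(x)-1\|<\|\delta\|$ by \eqref{goal} and the maximum principle. The last inequality also holds at $0$ and $\infty$. Taking for $x$ a semialgebraic choice of the point where the maximum defining $\eta_j$ is attained, we get $\eta_j=o(\delta_j)$.
\end{proof}

\subsection*{The distance to a rotation}
We write $a\asymp b$ if $a/b$ and $b/a$ are bounded. For each pair of twins we fix one index $j$ and one tube.

\begin{proposition}\label{gap}
Suppose that along a family some cycles are grouped into pairs of twins, and all the others are tame. Then $|\lambda_j\lambda_{j^*}-1|\asymp\eta_j^2$ for each pair.
\end{proposition}

\begin{proof}
Fix a pair, and write $\lambda,\eta,\delta$ for $\lambda_j,\eta_j,\delta_j$. For $a\ne0$, let $\zeta(a)$ be the ball $\|z/a-1\|\le\|\eta\|$, with coordinate $z=a(1+\eta u)$.

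\smallskip\noindent\textbf{Step 1: transition maps.}
Outside the balls $\zeta(p)$ about the poles we have $\|E-1\|\le\|\eta\|$. The inequality is strict. Otherwise, at the first point of equality on a path from $0$, the reduction would be nonconstant, and the norm would increase further in the direction of a pole.

So $F$ sends the point $\zeta(a)$ to $\zeta(\lambda a)$, with a tangent map
\[
G_a(u)=u+\beta_a/u+O(u^{-2})\qquad(u\to\infty).
\]
This is the identity if $\zeta(a)$ contains no pole. Not all $G_a$ are the identity, by the maximum principle and the definition of $\eta$. The residue theorem for $(E-1)\,dz/z$ gives
\begin{equation}\label{residue}
\frac1{\lambda_j\lambda_{j^*}}-1=E(\infty)-1=\eta^2\Bigl(\sum\beta_a+o(1)\Bigr),
\end{equation}
where the sum is over the distinct balls containing poles.

The balls $\zeta(\lambda^ka)$, $k\in\mathbb Z$, are distinct because $\|\eta\|<\|\delta\|$. For each such orbit that meets a pole, choose $a$ and $L$ so that all its poles lie in the balls with $0\le k<L$. Its \emph{transition map} $G$ is the tangent map of $F^L$ from $\zeta(a)$ to $\zeta(\lambda^La)$. The coefficient of $1/u$ in $G$ is the sum of the $\beta$'s along the orbit. At least one transition map has degree at least two, and we keep only those that do.

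Such a $G$ has a parabolic fixed point at $\infty$ with at least two attracting petals, and at least three if its $1/u$ coefficient vanishes. Each petal has a fixed immediate basin containing a critical value. So $G$ has at least two finite critical values, and at least three if the coefficient vanishes.

Each of them is a limit of critical values of $F_t^L$, since a limit of univalent inverse branches is univalent or constant. It is therefore the reduction of a point $x=f^k(c_l)\in\zeta(\lambda^La)$, for some $k$ and $l$. We say that $c_l$ \emph{accounts} for it. The forward orbit of $x$ under $F$ meets no further ball containing a pole, so $F^i(x)\in\zeta(\lambda^{L+i}a)$ for all $i\ge0$.

\smallskip\noindent\textbf{Step 2: unpaired critical points account for nothing.}
Suppose the $l$th cycle is unpaired, hence tame. Let $\Omega$ be the Fatou component of $f_t$ containing $x$; it is simply connected and omits $0$ and $\infty$. Take $n$ divisible by $n_0n_l$ and $n_j$. By Lemma \ref{tame}, the points $x$ and $f^n(x)$ are at bounded hyperbolic distance in $\Omega$. On the other hand, $|f^n(x)/x-1|$ is at least a fixed multiple of $\delta$. Koebe's theorem, in the coordinate $\log z$, shows that $\Omega$ contains a disk $|z/x-1|<c\delta$ with $c>0$ fixed.

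Let $\gamma$ be a large fixed circle in the $u$-coordinate of $\zeta(a)$. Since $\eta=o(\delta)$, we have $F_t^L(\gamma)\subset\Omega$ for small $t$. So $\gamma$ lies in a Fatou component of the $l$th basin, and one side of $\gamma$ lies in that component. But the outer side contains $0$. The inner side contains a pole of $F_t^L$, because $G$ has a finite pole. Neither point is in the $l$th basin, a contradiction.

\smallskip\noindent\textbf{Step 3: each critical point accounts for at most one value.}
Here we consider all pairs at once. Suppose $x=f^k(c_l)$ and $x'=f^{k'}(c_l)$, with $k\le k'$, are as above for tubes $T$ and $T'$. Take $n$ sufficiently divisible. The points $f^{ni}(x)$, $i\ge0$, lie in distinct directions at $\xi=\xi_{x,\|\delta x\|}\in T$, so they converge to $\xi$ in $\mathbf P^1$. Likewise the points $f^{ni}(x')$ converge to some $\xi'\in T'$.

By continuity $f^{k'-k}(\xi)=\xi'$, so $f^{k'-k}(T)\subset T'$ by Lemma \ref{twins}(1). The two pairs therefore coincide, $T=T'$, and $f^{k'-k}$ fixes $z_j$. Then $x'$ is in the forward orbit of $x$ under $F$. So both points belong to the same orbit of balls. Both lie in its ball $\zeta(\lambda^La)$, so $x=x'$.

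\smallskip\noindent\textbf{Step 4: the count.}
By Steps 2 and 3, the total number of finite critical values of the transition maps is at most twice the number of pairs. By Step 1, each pair contributes at least two. So each pair has exactly one transition map of degree at least two, and its $1/u$ coefficient is nonzero. Now apply \eqref{residue}.
\end{proof}

\section{Proof of Theorem \ref{main}}

Obstructed points lie in the closed set $\partial^\infty\HH$ by Corollary \ref{horodisk}. Conversely, fix $\sigma\in\partial^\infty\HH$ and $\epsilon>0$. We find an obstructed rational point within $O(\epsilon)$ of $\sigma$.

Let $\sigma'$ be obtained from $\sigma$ by multiplying by $e^{-2\pi\epsilon/m_j}$ each coordinate $\sigma_j$ that has modulus one and is not a root of unity. Then $\sigma'$ is rational. If it is obstructed we are done, so assume it is not.

\subsection{Divergence produces a family with twins}

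\begin{lemma}\label{family}
There is a family along which each $s_j$ tends to $\sigma_j$ or to $\sigma'_j$, there is at least one pair of twins, and every unpaired cycle is tame.
\end{lemma}

\begin{proof}
Take $s^k\to\sigma$ in $(\DD^*)^N$ with $[f_{s^k}]\to\infty$. For $|\sigma_j|=1$, choose $\tau_j\to0$ in \eqref{tau}, and move it for a time $h_j\in[0,1]$ by
\[
\begin{cases}
-1/\tau_j\mapsto-1/\tau_j+ih_j&\text{if $\sigma_j$ is a root of unity,}\\
\tau_j\mapsto\tau_j+i\epsilon h_j&\text{otherwise.}
\end{cases}
\]
Denote the resulting point by $s^k(h)$. The points $s^k(1,\dots,1)$ stay within bounded hyperbolic distance of $H_{\sigma'}$. By Corollary \ref{horodisk} and Lemma \ref{size}, we can choose $P$ so that $u=u_P$ is bounded on them.

We use a penalized maximum, as in Ekeland's variational principle \cite{Ekeland}. Put $K_k=u(s^k)^{1/2}\to\infty$, and let $h^k$ maximize
\[
u(s^k(h))+K_k\sum_jh_j .
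\]
Then $u(s^k(h^k))\ge K_k^2-NK_k\to\infty$. After passing to a subsequence, the set $S=\{j:h^k_j<1\}$ is thus nonempty and independent of $k$. We now work at the points $s^k(h^k)$. For $j\notin S$, the $j$th cycle is tame and $s_j\to\sigma'_j$.

Let $j\in S$. By maximality, increasing $h_j$ makes $u$ decrease at rate at least $K_k$. So one of the finitely many cross-ratios in the definition of $u$ moves with speed at least $K_k$. If $\sigma_j$ is not a root of unity, the Schwarz lemma then forces $\im\tau_j\to0$. In both cases, therefore, $s_j\to\sigma_j$ and $|\dot\lambda_j/\lambda_j|\asymp\delta_j^2$, where $\delta_j$ is defined using $\omega_j=\sigma_j^{m_j}$. Order the four points so that $|\chi|\le1$. Lemma \ref{differential}(2) gives $|b_j|\delta_j^2\to\infty$.

These conditions are semialgebraic on $\XX$, once we also mark four points for each $j\in S$. Curve selection gives a family with the same limit of $s$, along which the cycles outside $S$ are tame and $|b_j|\delta_j^2\to\infty$ for $j\in S$. Now apply Proposition \ref{large} and Lemma \ref{twins}.
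\end{proof}

\subsection{Twins produce an obstruction}
Fix the pairs, the marked points, the limits $\omega_j$ and the tameness constants given by Lemma \ref{family}. Then $\eta_j$ and $\delta_j$ are continuous functions on $(\DD^*)^N$.

There is $\epsilon_0>0$ with the following property. Suppose the unpaired cycles are tame, and
\begin{equation}\label{region}
|\lambda_j-\omega_j|\le\epsilon_0,\qquad\eta_j\le\epsilon_0\delta_j\qquad\text{for every pair.}
\end{equation}
Then
\begin{equation}\label{uniform}
\epsilon_0\eta_j^2\le|\lambda_j\lambda_{j^*}-1|\le\eta_j^2/\epsilon_0\qquad\text{for every pair.}
\end{equation}
Indeed, if there were no such $\epsilon_0$, curve selection would give a family contradicting Proposition \ref{gap}.

For each pair write $\tau=\tau_j$ and $\tau'=\tau_{j^*}$. Along the family of Lemma \ref{family} both tend to $0$, and $\lambda_j\lambda_{j^*}=e^{2\pi i(\tau+\tau')}$. Hence
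\[
|\tau+\tau'|\asymp\eta_j^2=o(\delta_j^2).
\]
Choose a real $x\ne0$, small compared with $\epsilon$ and $\epsilon_0$, such that $\omega_je^{2\pi ix}$ is a root of unity other than $1$. We take $x\re\tau\ge0$ for small $t$.

Start at a point of the family with $t$ very small. Keep the unpaired coordinates fixed, and move all pairs simultaneously in three stages.
\begin{enumerate}
\item Move $\tau'$ along a straight segment to $-\bar\tau$.
\item Move $\tau$ horizontally until $\re\tau=x$, keeping $\tau'=-\bar\tau$.
\item Move $\tau$ vertically down towards $x$, keeping $\tau'=-\bar\tau$.
\end{enumerate}
Along this path, $|\tau+\tau'|$ is at most twice its initial value, since $\im\tau\le|\tau+\tau'|$. Also $|\tau|$ is at least its initial value. So $|\lambda_j\lambda_{j^*}-1|/\delta_j^2$ is uniformly as small as we please. Wherever \eqref{region} holds, \eqref{uniform} therefore improves it to $\eta_j\le\epsilon_0\delta_j/2$. By continuity, \eqref{region} holds along the whole path. At its end $\lambda_j\lambda_{j^*}\to1$, so $\eta_j\to0$.

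The maps diverge along this path. Suppose instead that a subsequence converges, after conjugation, to a map $g$ of degree $d$. The two ends of a tube converge to fixed points of $g^{n_j}$ with multipliers of modulus one and different from $1$. These fixed points are simple, hence distinct. So $\eta_j$ converges to the corresponding positive number for $g$, a contradiction.

The path ends at a rational point $\sigma''$, which is within $O(\epsilon)$ of $\sigma$ if $t$ is small. In the last stage the paired coordinates move radially and the others are constant. So the path eventually lies in the set $H_{\sigma''}$, whatever the value of $R$. By Corollary \ref{horodisk}, the point $\sigma''$ is obstructed. This proves Theorem \ref{main}. \qed

\subsection{The corollaries}
Corollary \ref{jordan} follows at once from Theorem \ref{main} and Lemma \ref{shape}.

\begin{proof}[Proof of Corollary \ref{bicritical}]
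Suppose $\sigma$ is obstructed. The center $f_0$ of $\HH$ is postcritically finite, has two critical points, and is not conjugate to a polynomial. By Pilgrim's theorem \cite{Pilgrim}, all Fatou components of such a map are Jordan domains. The same then holds throughout $\HH$.

By Lemma \ref{shape}, the two cycles have the same period $p\ge2$. The graph $\Gamma_\sigma$ has $p$ components $\Gamma_a$, each consisting of $q\ge2$ arcs joining two attracting points. Through its action on the sectors at these points, $f$ permutes the $pq$ faces of the $\Gamma_a$ in a single cycle. A Jordan curve separating the two critical values has no homeomorphic lift, so both critical values lie in one face of each $\Gamma_a$. Every other face is the homeomorphic image of the preceding face in the cycle.

Call a face \emph{occupied} if it contains another component of $\Gamma_\sigma$. Suppose the Fatou components of the two critical values meet different components of $\Gamma_\sigma$. Then every face containing the critical values is occupied. So the successor of an occupied face is occupied, and all faces are occupied. But take an occupied face of some $\Gamma_a$ that is minimal under inclusion, and a component $\Gamma_b$ inside it. The faces of $\Gamma_b$ not containing $\Gamma_a$ are unoccupied, a contradiction.

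So these two Fatou components meet the same $\Gamma_a$. We pass to $f_0$, whose postcritical set $Z$ has $2p$ points. Internal rays give, for each $a$, periodic arcs joining the two points of $Z$ that correspond to $\Gamma_a$. The arcs for different $a$ are disjoint, and for one value of $a$ they join the critical values.

Call a simple closed curve \emph{admissible} if it misses one chosen arc for each $a$ and has chosen arcs on both sides. Such curves exist because $p\ge2$, and they are essential and nonperipheral in $\widehat\CC\setminus Z$. One side of an admissible curve contains a chosen arc and no critical value. Lift this side homeomorphically so that it contains the periodic preimage of that arc. The lift contains no critical point, so its boundary is admissible.

Repeating this gives infinitely many closed geodesics of $\widehat\CC\setminus Z$ whose lengths strictly decrease, by the Schwarz lemma. But only finitely many closed geodesics have length below a given bound. So no rational point is obstructed, and Theorem \ref{main} applies.
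\end{proof}

\end{document}
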